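# The sharp Bogomolov bound for abelian varieties and tori

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $V$ be a subvariety of a polarized abelian variety or of a torus, and suppose that $V$ is not a coset. We prove that its essential minimum is at least $c/\omega(V)$, where $\omega(V)$ is its obstruction index and $c>0$ depends only on the ambient dimension. This is the optimal quantitative form of the Bogomolov conjecture, predicted by David–Philippon and Amoroso–David. As an application, Lehmer's conjecture holds for irreducible integer polynomials whose Newton polytope has dimension at least two.

## 1. Introduction

Varieties are irreducible and defined over $\overline{\mathbb Q}$. The ambient group is one of the following:

* an abelian variety $A$ of dimension $g$, with a symmetric ample line bundle $L$ and its Néron–Tate height $\hat h$;
* the torus $\mathbb G_m^n\subset\mathbb P^n$, with $L=\mathcal O(1)$ and the absolute logarithmic Weil height $\hat h$.

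Degrees are taken with respect to $L$. The *essential minimum* $\mu(V)$ is the infimum of the $\theta$ such that $\{x\in V(\overline{\mathbb Q}):\hat h(x)\le\theta\}$ is Zariski dense in $V$.

A *coset* is a translate of a connected algebraic subgroup. Let $\langle V\rangle$ be the smallest coset containing $V$. We call $V$ *transverse* in a group $G$ if $\langle V\rangle=G$. If $V$ is not a coset, its *obstruction index* is
$$\omega(V)=\min_{V\subseteq Z\subsetneq\langle V\rangle}\left(\frac{\deg Z}{\deg\langle V\rangle}\right)^{1/(\dim\langle V\rangle-\dim Z)},$$
where $Z$ runs over subvarieties. If $V$ is transverse in the ambient group, $\omega(V)$ is at most the least degree of a hypersurface containing $V$, which is the index used in [AD03, Ga10a].

**Theorem A.** *If $V\subset A$ is not a coset, then*
$$\mu(V)\ \ge\ \frac{1}{10^{10}\,g^{16}\,\omega(V)}.$$

**Theorem B.** *There is $c(n)>0$ such that $\mu(V)\ge c(n)/\omega(V)$ for every $V\subset\mathbb G_m^n$ that is not a coset.*

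The dependence on $\omega$ is optimal. Put $q=\ell^2$ in the abelian case and $q=\ell$ in the toric case. If $V$ is transverse and $V'$ is a component of $[\ell]^{-1}V$, then $\mu(V')=\mu(V)/q$ and $\omega(V')\le q\,\omega(V)$.

**Corollary C.** *Let $X$ be a closed subset of $A$ or $\mathbb G_m^n$ cut out by sections of $L^{\otimes\delta}$. Let $X^\circ$ be the complement in $X$ of the positive-dimensional cosets contained in $X$. Put $c=10^{-10}g^{-16}$, respectively $c=c(n)$. For every $\theta<c/\delta$, only finitely many points of $X^\circ(\overline{\mathbb Q})$ have height at most $\theta$.*

**Corollary D.** *There is an absolute constant $c>0$ with the following property. If $F\in\mathbb Z[x_1,\dots,x_n]$ is irreducible and its Newton polytope has dimension at least $2$, then its logarithmic Mahler measure satisfies $m(F)\ge c$.*

### Previous results

Positivity of $\mu(V)$ is due to Ullmo [Ul98] and Zhang [Zh98] for abelian varieties, and to Zhang [Zh95a] for tori. Bounds of order $1/\omega(V)$ were conjectured by David and Philippon (see [DP07]) and by Amoroso and David [AD03].

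* **General abelian varieties.** David and Philippon [DP02] gave explicit lower bounds. These involve a large power of $\deg V$ and depend on $A$.
* **Abelian varieties with many ordinary primes.** Galateau [Ga10a, Ga10b] proved $\mu(V)\ge c(A)\,\omega(V)^{-1}(\log (3\deg V))^{-\kappa(g)}$ for transverse $V$, provided that $A$ has a positive density of ordinary primes. That hypothesis is an open conjecture in general. Checcoli, Veneziano and Viada [CVV12] deduced a version for non-transverse $V$, with an $\varepsilon$ loss in the exponents.
* **Uniform bounds.** Gao, Ge and Kühne [GGK] proved a lower bound depending only on $g$ and $\deg V$, with unspecified dependence on both. Lin, Lu and Yap [LLY] gave another proof. Yu, Yuan and Zhou [YYZ] obtained explicit bounds for curves in their Jacobians.
* **Tori.** Amoroso and David [AD03] proved Theorem B for transverse $V$ up to a power of a logarithm, and Amoroso and Viada [AV09] improved that power. Corollary D was known up to a power of the logarithm of the degree [AD00].

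Theorem A removes from Galateau's theorem the unproved hypothesis, the logarithm, and all dependence of the constant on $A$, $L$ and the field of definition. Theorem B removes the logarithm for tori.

We do not bound the number of exceptional points in Corollary C, and we do not recover the growth with the Faltings height obtained in [GGK]. The arithmetic versions of the conjectures, which include points and hence Lehmer's problem in one variable, are not addressed.

### Method

We first replace $V$ by a transverse curve $C\subset V$ of comparable essential minimum. The degree of $C$ may be enormous, but it enters no final estimate.

The arithmetic Hodge index theorem shows that several natural measures on $C(\mathbb C)$ are nearly proportional. Stokes' theorem then shows that they are nearly stationary for a heat flow on the ambient group. Consequently $C(\mathbb C)$ is equidistributed *in the whole of* $A(\mathbb C)$ at scales above $\sqrt{\mu(C)}$. A subvariety $Z\supset C$ of small degree is too thin to allow this. The toric proof follows the same plan at scale $\mu(C)$.

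Comparing canonical measures on a curve and on its powers is an idea of Zhang [Zh95b, Zh98] and Ullmo [Ul98]. The forms $\beta_{kl}$ below also appear in Zhang's $\varphi$-invariant [Zh10]. Measuring equidistribution by Dirichlet energy follows Favre and Rivera-Letelier [FR06].

## 2. Tools and reduction to curves

### Conventions

We work over a sufficiently large totally imaginary number field $K$. Heights and arithmetic intersection numbers are divided by $[K:\mathbb Q]$.

The letter $\sigma$ runs over one embedding $K\to\mathbb C$ from each conjugate pair, and $\operatorname{Av}$ denotes the average over $\sigma$. A function on $X(\mathbb C)$ means a family of functions on the spaces $X_\sigma(\mathbb C)$. **An integral over complex points that does not specify $\sigma$ is averaged over $\sigma$.**

We normalize $dd^c=\frac i\pi\partial\bar\partial$. The energy of a real function $u$ on a curve is
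$$\mathcal E(u)=\int du\wedge d^cu=\frac1{2\pi}\int|\nabla u|^2\,d\mathrm{Area},$$
for any conformal metric.

For a smooth real function $F$, let $\overline{\mathcal O}(F)$ be the trivial bundle with $\|1\|=e^{-F}$ at the infinite places. Its curvature is $dd^cF$, and
$$\overline{\mathcal O}(F)\cdot\bar M_1\cdots\bar M_d=\int F\,c_1(\bar M_1)\cdots c_1(\bar M_d).$$

The bundle $L$ has a canonical nef adelic metric $\bar L$, with height $\hat h$ and $[\ell]^*\bar L=q\bar L$ [Zh95b]. Intersection numbers of subvarieties of $\mathbb G_m^n$ refer to their closures in $\mathbb P^n$.

### Results used

Let $X$ be a projective variety of dimension $d$.

**(Z) Zhang's inequality** [Zh95b]. If $\bar M$ is nef and $M$ is ample, the essential minimum $\mu_{\bar M}(X)$ of the associated height satisfies
$$\mu_{\bar M}(X)\le \bar M^{d+1}/M^d\le(d+1)\,\mu_{\bar M}(X).$$
Intersection numbers of nef adelic bundles are nonnegative.

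**(I) The induction formula** [CT09]. If $\bar M,\bar N$ are nef and $s\ne0$ is a section of $M$, then
$$\bar M\cdot\bar N^d=\bar N^d\cdot\operatorname{div}(s)-\sum_v n_v\int_{X_v^{\rm an}}\log\|s\|_v\,c_1(\bar N)_v^d .$$
Here $n_v=[K_v:\mathbb Q_v]/[K:\mathbb Q]$, and each measure is positive of mass $N^d$.

**(H) The arithmetic Hodge index theorem** (Faltings, Hriljac, Moriwaki; in this form [YZ17]). On a smooth curve, $\bar D^2\le0$ for every integrable $\bar D$ of degree $0$. On a smooth surface, let $\bar S$ be nef with $S$ big. Then $\bar D^2\cdot\bar S\le0$ for every integrable $\bar D$ with $D\cdot S=0$. The Cauchy–Schwarz inequality therefore holds for these semidefinite forms.

**(L) Lelong's inequality.** A closed analytic subset of $\mathbb C^g$ of pure dimension $m$ has volume at least $\pi^m\tau^{2m}/m!$ in any ball of radius $\tau$ centred at one of its points.

**(G) Gaussian smoothing.** Let $Y$ be a standard Gaussian vector in $\mathbb R^N$, and let $f$ be bounded and measurable. Every derivative of $x\mapsto\mathbf E f(x+Y)$ along $m$ unit vectors is bounded by $\sqrt{m!}\,\|f\|_\infty$. Indeed, it equals $\mathbf E[f(x+Y)P(Y)]$ for a Hermite polynomial $P$, and $\mathbf E P(Y)^2$ is the permanent of the Gram matrix of the $m$ vectors.

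### Slicing

**Lemma 2.1.** *Let $G$ be an abelian variety or a subtorus of $\mathbb G_m^n$, of dimension $g$. Let $V\subsetneq G$ be transverse in $G$, and let $\varepsilon>0$. There is a curve $C\subseteq V$, transverse in $G$, with $\mu(C)\le g\,\mu(V)+\varepsilon$.*

*Proof.* A subvariety is transverse if and only if its tangent spaces at smooth points, translated to the origin, span $\operatorname{Lie}G$. One implication is clear. For the other, the sum map $V^k\to G$ is dominant for large $k$, hence generically smooth.

Suppose $d=\dim V\ge2$. Fix $m$ such that the sections of $L^{\otimes m}$, on $A$ or on $\mathbb P^n$, separate all subschemes of length at most $2g$. Fix a basis $(s_i)$ of these sections. Let $V_\zeta$ be the divisor cut on $V$ by
$$s_\zeta=[\ell]^*\Big(\sum_i\zeta_is_i\Big).$$
This linear system defines a finite morphism on the projective closure of $V$. By Bertini's theorems, for general $\zeta$ the divisor on that closure is irreducible of multiplicity one, meets $V^{\rm sm}$, and is smooth there.

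We claim that a general $V_\zeta$ is transverse. Consider tuples $(x_i,v_i)_{i\le g}$ with $x_i\in V^{\rm sm}$, the points $[\ell]x_i$ distinct, and $0\ne v_i\in T_{x_i}V$. They form an irreducible variety. The $\zeta$ for which $s_\zeta$ vanishes at each $x_i$ and along each $v_i$ form a vector bundle over it. The total space is irreducible, and it dominates the space of all $\zeta$ because $\dim V_\zeta\ge1$. The condition that the $v_i$ span $\operatorname{Lie}G$ defines a nonempty open subset, which must also dominate. This proves the claim.

Roots of unity are Zariski dense, so we may choose a general $\zeta$ whose coordinates are roots of unity. Then $\sum_vn_v\log\sup\|s_\zeta\|_v\le c_0$, with $c_0$ independent of $\ell$ and $\zeta$. Since $\deg V_\zeta=mq\deg V$, formula (I) gives
$$\frac{\bar L^{d}\cdot V_\zeta}{\deg V_\zeta}\le\frac{\bar L^{d+1}\cdot V}{\deg V}+\frac{c_0}{mq}.$$
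Take $\ell$ large and repeat until a curve $C$ is reached. By (Z), $\mu(C)\le(d+1)\mu(V)+\varepsilon$, and $d+1\le g$. ∎

The main work is the following statement.

**Proposition 2.2.** *Let $G$ be as in Lemma 2.1. Let $C$ be a curve transverse in $G$, and let $C\subseteq Z\subsetneq G$ with $\dim Z=m$. Then*
$$\left(\frac{\deg G}{\deg Z}\right)^{1/(g-m)}\le\kappa\,\mu(C),$$
*where $\kappa=10^{10}g^{15}$ in the abelian case, and $\kappa$ depends only on $n$ in the toric case.*

*Proof of Theorems A and B from Proposition 2.2.* Translations preserve degrees, and hence $\omega$.

In the abelian case, write $\langle V\rangle=y+G$ with $y$ in the complementary abelian subvariety of $G$ with respect to $L$. Then $\hat h(y+x)=\hat h(y)+\hat h(x)$ for $x\in G$, so $\mu(V-y)\le\mu(V)$.

In the toric case, choose $y\in V$ with $\hat h(y)\le\mu(V)+\varepsilon$. Then $y^{-1}V$ is transverse in a subtorus $G$, and $\mu(y^{-1}V)\le(n+1)(\mu(V)+\varepsilon)$.

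In either case, apply Lemma 2.1 to the translate. Then apply Proposition 2.2 to a subvariety $Z$ realizing its obstruction index, and let $\varepsilon\to0$. ∎

From now on $C$ also denotes the smooth projective model of the curve, and **$\mu$ is any real number greater than $\mu(C)$**.

## 3. Abelian varieties

Here $G=A$ and $g\ge2$.

### 3.1. Adapted coordinates

By transversality, the Hermitian form $\frac i2\int_{C_\sigma}\alpha\wedge\bar\alpha'$ on holomorphic $1$-forms of $A_\sigma$ is positive definite. Choose linear coordinates $z_k$ on the universal cover of $A_\sigma$ such that
$$c_1(\bar L)=\frac i2\sum_k dz_k\wedge d\bar z_k,\qquad \frac i2\int_{C_\sigma}dz_k\wedge d\bar z_l=d_k\delta_{kl},\qquad d_1\ge\dots\ge d_g>0.$$
On $C_\sigma$ put
$$\eta_k=\frac{dz_k}{\sqrt{d_k}},\qquad\beta_{kl}=\frac i2\,\eta_k\wedge\bar\eta_l,\qquad\nu=\beta_{11}.$$
Thus $\nu$ is a probability measure. Call $j$ a *break* if $j=g$ or $d_j>d_{j+1}$.

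**Lemma 3.1.** *The $d_k$ do not depend on $\sigma$. For each break $j$ there is a class $H\in\mathrm{NS}(A)_{\mathbb R}$ whose invariant curvature form at every $\sigma$ is $\frac i2\sum_{k\le j}d_k^{-1}dz_k\wedge d\bar z_k$.*

*Proof.* Let $\pi:\operatorname{Jac}(C)\to A$ be the induced homomorphism. Let $\pi^\dagger$ be its adjoint for the principal polarization and $L$.

Extend the $\eta_k$ to an orthonormal basis of $H^0(C_\sigma,\Omega^1)$. This gives unitary coordinates $w_k$ on the Jacobian, in which $\pi$ is $z_k=\sqrt{d_k}\,w_k$. Hence the Rosati-symmetric endomorphism $\alpha=\pi\pi^\dagger$ acts as $\operatorname{diag}(d_k)$. Its characteristic polynomial $\prod_k(X-d_k)^2$ is independent of $\sigma$.

Choose a real polynomial $p$ with $p(d_k)=1/d_k$ for $k\le j$ and $p(d_k)=0$ for $k>j$. The polarization $L$ identifies $\mathrm{NS}(A)_{\mathbb R}$ with the symmetric part of $\operatorname{End}(A)_{\mathbb R}$ [BL04, §5.2]. Take for $H$ the class corresponding to $p(\alpha)$. ∎

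Symmetric representatives with their canonical metrics define a linear map $H\mapsto\bar H$ on $\mathrm{NS}(A)_{\mathbb R}$. For the class in Lemma 3.1, both $H$ and $L/d_j-H$ are nef. Therefore
$$0\le\hat h_H\le\hat h/d_j.\tag{1}$$

### 3.2. The arithmetic estimate

**Lemma 3.2.** *Let $j$ be a break and $u$ a smooth real function on $C(\mathbb C)$. Let $M_\sigma^0$ be the trace-free part of the Hermitian matrix $M_\sigma=\big(\int_{C_\sigma}u\,\beta_{kl}\big)_{k,l\le j}$. In the Hilbert–Schmidt norm,*
$$\big(\operatorname{Av}\|M_\sigma^0\|\big)^4\le16\,g^3\,\frac{\mu}{d_j}\,\|u\|_\infty^2\,\mathcal E(u).$$

*Proof.* We may assume $j\ge2$. On $C\times C$, with points $(x,y)$, set
$$\bar S_\pm=(x\pm y)^*\bar H,\qquad\bar B=x^*\bar H+y^*\bar H,\qquad\bar P=\bar S_+-\bar B.$$
The parallelogram law gives $\bar S_\pm=\bar B\pm\bar P$. Write $\beta=\sum_{k\le j}\beta_{kk}$. Then
$$c_1(\bar B)=\beta(x)+\beta(y),\qquad c_1(\bar P)=\frac i2\sum_{k\le j}\big(\eta_k(x)\wedge\bar\eta_k(y)+\eta_k(y)\wedge\bar\eta_k(x)\big).$$
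It follows that
$$c_1(\bar B)^2=2\beta(x)\beta(y),\quad c_1(\bar B)c_1(\bar P)=0,\quad c_1(\bar P)^2=-2\sum_{k,l\le j}\beta_{kl}(x)\beta_{lk}(y).\tag{2}$$
In particular $B^2=2j^2$, $B\cdot P=0$, $P^2=-2j$, and $S_+^2>0$.

Although $H$ is only a real nef class, we may apply (Z) to $\bar B$ and (H) to $\bar S_+$. To see this, approximate $H$ by rational ample classes. For these, $B$ is ample, $S_+$ is big, the bundles $\bar B,\bar S_\pm$ are nef, and (1) holds with $1/d_j+o(1)$ in place of $1/d_j$. Statement (H) can be written as
$$\Big(\bar N-\frac{N\cdot S_+}{B\cdot S_+}\bar B\Big)^2\cdot\bar S_+\le0\quad\text{for all integrable }\bar N.$$
All these inequalities pass to real coefficients and to the limit.

Put $\bar D=\bar P+\bar B/j$ and $F(x,y)=u(x)u(y)$. Then $D\cdot S_+=0$, and (2) gives
$$\bar D\cdot\overline{\mathcal O}(F)\cdot\bar S_+=-2\operatorname{Av}\Big(\operatorname{tr}M_\sigma^2-\frac{(\operatorname{tr}M_\sigma)^2}{j}\Big)=-2\operatorname{Av}\|M_\sigma^0\|^2.\tag{3}$$

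Next, $\bar D=a\bar S_+-b\bar S_-$ with $a=\frac12(1+1/j)$ and $b=\frac12(1-1/j)$. Products of nef classes are nonnegative, so
$$-\bar D^2\cdot\bar S_+\le\tfrac12\bar S_+^2\cdot\bar S_-\le\tfrac16(\bar S_++\bar S_-)^3=\tfrac43\bar B^3.$$
By (1), the essential minimum of $\bar B$ is at most $2\mu/d_j$. Hence (Z) gives $\bar B^3\le12j^2\mu/d_j$, and
$$-\bar D^2\cdot\bar S_+\le16j^2\mu/d_j.\tag{4}$$

Finally $c_1(\bar S_+)\le2c_1(\bar B)$, so
$$-\overline{\mathcal O}(F)^2\cdot\bar S_+=\int dF\wedge d^cF\wedge c_1(\bar S_+)\le4j\,\|u\|_\infty^2\,\mathcal E(u).\tag{5}$$
By (H), the square of (3) is at most the product of the bounds (4) and (5). The lemma follows, since $(\operatorname{Av}\|M^0_\sigma\|)^2\le\operatorname{Av}\|M^0_\sigma\|^2$. ∎

### 3.3. The heat flow

Let $\lambda$ be the Haar probability measure on $A_\sigma(\mathbb C)$. Let $Y$ be a standard Gaussian vector in $\mathbb C^g=\mathbb R^{2g}$, and let $\gamma_r$ be the law of $rY$.

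**Proposition 3.3.** *For all $r>0$ and all Borel sets $\Omega_\sigma\subset A_\sigma(\mathbb C)$,*
$$\Big|\operatorname{Av}\big((\nu*\gamma_r)(\Omega_\sigma)-\lambda(\Omega_\sigma)\big)\Big|\le16\,g^3\,(\mu/r^2)^{1/4}.$$

*Proof.* Put $f=1_\Omega-\frac12$. For $t\ge0$ define
$$r_k=(r^2+td_k)^{1/2},\qquad f_t(z)=\mathbf E f\big(z+(r_kY_k)_k\big),\qquad\Phi(t)=\int f_t\,d\nu .$$
All $d_k$ are positive, so on each $A_\sigma$ the function $f_t$ converges uniformly to the mean of $f$. We must therefore bound $|\Phi(0)-\Phi(\infty)|$.

Write $\partial_k=\partial/\partial z_k$. The heat equation and Stokes' theorem on $C$ give
$$\partial_tf_t=2\sum_kd_k\,\partial_k\bar\partial_kf_t,\qquad 0=\int\frac i2\partial\bar\partial f_t=\sum_{k,l}\sqrt{d_kd_l}\int(\partial_k\bar\partial_lf_t)\,\beta_{kl}.$$
With $u_{kl}=r_kr_l\,\partial_k\bar\partial_lf_t$, we obtain
$$\Phi'(t)=-2\sum_{k,l}\frac{\sqrt{d_kd_l}}{r_kr_l}\int u_{kl}\,(\beta_{kl}-\delta_{kl}\nu).\tag{6}$$

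Let $u$ be the real or imaginary part of $u_{kl}$. In the coordinates $z_k/r_k$, it is one quarter of a sum or difference of two second derivatives of $f_t$. By (G), in these coordinates $|u|\le\sqrt2/4$ and $|\nabla u|\le\sqrt6/4$. The area of $C_\sigma$ in the corresponding metric is $\sum_kd_k/r_k^2\le g/t$. Thus
$$\|u\|_\infty^2\,\mathcal E(u)\le\frac18\cdot\frac1{2\pi}\cdot\frac38\cdot\frac gt\le\frac{g}{128\,t}.$$

Fix $k,l$, and let $j$ be the break with $d_j=\min(d_k,d_l)$. For real $u$, consider $\int_{C_\sigma}u(\beta_{kl}-\delta_{kl}\nu)$.

* If $k=l$, it is a difference of two diagonal entries of $M_\sigma^0$, so its modulus is at most $\sqrt2\,\|M_\sigma^0\|$.
* If $k\ne l$, it is an off-diagonal entry, so its modulus is at most $\|M_\sigma^0\|/\sqrt2$.

Since $u_{kk}$ is real, Lemma 3.2 gives in both cases
$$\Big|\int u_{kl}(\beta_{kl}-\delta_{kl}\nu)\Big|\le\sqrt2\Big(\frac{g^4\mu}{8td_j}\Big)^{1/4}\le g\Big(\frac{\mu}{td_j}\Big)^{1/4}.$$

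Substitute $s=td_j/r^2$. Because $\sqrt{d_i}/r_i\le t^{-1/2}$ for every $i$,
$$\frac{\sqrt{d_kd_l}}{r_kr_l}\,dt\le\frac{\sqrt{d_j}}{r_j\sqrt t}\,dt=\frac{ds}{\sqrt{s(1+s)}}.$$
Summing the $g^2$ terms of (6), we find
$$\int_0^\infty|\Phi'(t)|\,dt\le2g^3\Big(\frac\mu{r^2}\Big)^{1/4}\int_0^\infty\frac{ds}{s^{3/4}(1+s)^{1/2}}.$$
Splitting the last integral at $s=1$ shows that it is at most $8$. ∎

### 3.4. Proof of Proposition 2.2 for abelian varieties

Take $r^2=2^{24}g^{12}\mu$ and $\tau^2=4gr^2$. Let $\Omega_\sigma$ be the closed $\tau$-neighbourhood of $Z_\sigma(\mathbb C)$ for the flat metric $\sum|dz_k|^2$.

The measure $\nu$ is supported on $Z_\sigma$, and $\mathbf E|rY|^2=2gr^2$. Markov's inequality gives $(\nu*\gamma_r)(\Omega_\sigma)\ge\frac12$. By Proposition 3.3, $\lambda(\Omega_\sigma)\ge\frac14$ for some $\sigma$.

Let $\tilde Z\subset\mathbb C^g$ be the preimage of $Z_\sigma$. The volumes of $Z_\sigma$ and $A_\sigma$ are $\deg Z/m!$ and $\deg A/g!$. By Fubini's theorem, the mean over $x\in A_\sigma$ of the volume of $\tilde Z\cap B(x,g\tau)$ is
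$$\frac{\deg Z}{m!}\cdot\frac{\pi^g(g\tau)^{2g}}{\deg A}.$$
For $x\in\Omega_\sigma$, that volume is at least $\pi^m((g-1)\tau)^{2m}/m!$, by (L). Since $(g/(g-1))^{2m}\le e^2$, we get
$$\frac14\le e^2\,\frac{\deg Z}{\deg A}\,(\pi g^2\tau^2)^{g-m}.$$
Hence
$$\Big(\frac{\deg A}{\deg Z}\Big)^{1/(g-m)}\le4\pi e^2g^2\tau^2=2^{28}\pi e^2g^{15}\mu<10^{10}g^{15}\mu .$$
Let $\mu$ decrease to $\mu(C)$. This completes the proof of Theorem A. ∎

## 4. Tori

Now $G\subseteq\mathbb G_m^n$ is a subtorus of dimension $g$. **All implied constants depend only on $n$.**

Let $W\subseteq\mathbb R^n$ be the real span of the cocharacters of $G$, with the induced Euclidean structure. Put $\mathbb T=W/(W\cap2\pi\mathbb Z^n)$. The maps $u=(\log|x_i|)_i$ and $\theta=(\arg x_i)_i$ identify $G(\mathbb C)$ with $W\times\mathbb T$.

### 4.1. The arithmetic estimate

Let $C^\circ\subset C$ be the complement of the zeros and poles of the coordinates. For $P\notin C^\circ$ put $v_P=(\operatorname{ord}_Px_i)_i\in W$. By transversality the $v_P$ span $W$, so
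$$N(a)=\sum_P|\langle a,v_P\rangle|$$
is a norm on $W$.

The function $u_a=\langle a,u\rangle$ is harmonic on $C^\circ$. For $s\in\mathbb R$, let $m_{a,s}$ be the positive measure $dd^c|u_a-s|$ on $C^\circ$. As currents on $C$,
$$m_{a,s}=dd^c|u_a-s|+\sum_P|\langle a,v_P\rangle|\,\delta_P .$$
Thus $m_{a,s}$ has mass $N(a)$ and depends weakly continuously on $(a,s)$. Integrating in $s$ over an interval $J$ gives
$$\int_{\{u_a\in J\}}du_a\wedge d^cu_a=\tfrac12N(a)\,|J|.\tag{7}$$

Let $\nu=c_1(\bar L|_C)/\deg C$. This is a probability measure on each $C_\sigma$. It has no atoms, because its local potentials are continuous.

**Lemma 4.1.** *For $a\in W$, $s\in\mathbb R$ and smooth real $w$ on $C(\mathbb C)$,*
$$\int|u_a|\,d\nu\ll|a|\mu,\qquad\Big|\int w\,dm_{a,s}-N(a)\int w\,d\nu\Big|^2\ll N(a)\,(|a|\mu+|s|)\,\mathcal E(w).$$

*Proof.* First take $s=0$ and $0\ne a\in W\cap\mathbb Z^n$. Let $\bar M$ be the pullback by $x^a:C\to\mathbb P^1$ of $\mathcal O(2)$ with its canonical metric. It is nef, with curvature $m_{a,0}$ and degree $N(a)\le2|a|_1\deg C$. Its height is at most $2|a|_1\hat h$. Applying (Z) to $\bar M+|a|_1\bar L$ gives
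$$\bar M\cdot\bar L\le9\,|a|_1\,\mu\deg C.\tag{8}$$

The section $X_0X_1$ of $\mathcal O(2)$ pulls back to a section with $-\log\|\cdot\|_v=\big|\log|x^a|_v\big|\ge0$ at every place. So (I) and (8) give the first estimate.

The bundle $\bar D=\bar M-\frac{N(a)}{\deg C}\bar L$ has degree $0$, and (8) gives $-\bar D^2\le18N(a)|a|_1\mu$. The second estimate is the Cauchy–Schwarz inequality from (H), applied to $\bar D$ and $\overline{\mathcal O}(w)$.

Homogeneity, weak continuity and Fatou's lemma extend both estimates to all $a\in W$.

Finally, $\phi=|u_a-s|-|u_a|$ extends to a Lipschitz function on $C(\mathbb C)$, with $dd^c\phi=m_{a,s}-m_{a,0}$. By (7), $\mathcal E(\phi)=2N(a)|s|$. The case of general $s$ follows from $|\int w\,dd^c\phi|^2\le\mathcal E(w)\mathcal E(\phi)$. ∎

### 4.2. Approximate translation invariance

By John's ellipsoid theorem, there are an orthonormal basis $e_1,\dots,e_g$ of $W$ and numbers $d_k>0$ with
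$$N\Big(\sum_k a_ke_k\Big)\asymp\Big(\sum_kd_k^2a_k^2\Big)^{1/2}.\tag{9}$$
Subscripts on $u,\theta,v_P$ now refer to this basis. On $C^\circ$ we have $d\theta_k=2\pi\,d^cu_k$.

For $r\ge\mu$ and $t>0$, put
$$r_k=r+td_k,\qquad p_k=\frac{td_k}{r_k},\qquad\mu_k=\frac\mu{r_k},\qquad\varepsilon=\max_k\min(p_k,\mu_k),\qquad D_k=r_k\frac{\partial}{\partial\theta_k}.$$
The numbers $p_k,\mu_k,\varepsilon$ lie in $(0,1]$.

**Lemma 4.2.** *Let $f=(f_\sigma)$ be smooth real functions on $\mathbb T$ such that $f$, $D_kf$ and $D_kD_lf$ are all $O(1)$. Put $b_k=\int(D_kf)(\theta)\,d\nu$. Then $p_k|b_k|\ll\varepsilon^{1/14}$ for all $k$.*

*Proof.* Let $I=\{k:\mu_k\le\varepsilon\}$. For $k\notin I$ we have $p_k\le\varepsilon$, and the claim is clear. So assume $I\ne\emptyset$. Set
$$\eta=\varepsilon^{4/7},\quad R=\varepsilon^{-1/7},\quad U_k=\frac{u_k}{r_k},\quad\rho=\Big(\eta^2+\sum_{k\in I}U_k^2\Big)^{1/2},\quad\xi_i=\frac{U_i}\rho\ \ (i\in I).$$

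For real $1$-forms use the conformally invariant norm $\|\alpha\|^2=\frac t{2\pi}\int|\alpha|^2\,d\mathrm{Area}$. Then $\|dw\|^2=t\,\mathcal E(w)$ and $|t\int\alpha\wedge\alpha'|\ll\|\alpha\|\|\alpha'\|$. By (7), (9) and Lemma 4.1, for every $T>0$,
$$\big\|1_{\{|U_k|\le T\}}\,dU_k\big\|^2\ll Tp_k,\qquad\int|U_k|\,d\nu\ll\mu_k.\tag{10}$$
The first bound also holds for $d^cU_k$. Fix a smooth $\chi_0:\mathbb R\to[0,1]$ that equals $1$ on $[-1,1]$ and is supported in $[-2,2]$.

*Step 1: the measures $dd^c\rho$ and $dd^c(\xi_iU_k)$ are nearly multiples of $\nu$.* Put $V_P=(v_{P,k}/r_k)_{k\in I}$. Summing over the $P$ with $V_P\ne0$, define
$$c=t\sum_P|V_P|,\qquad c_{ik}=t\sum_P\frac{V_{P,i}V_{P,k}}{|V_P|}\qquad(i,k\in I).$$
By (9), $|c_{ik}|\le c\ll1$. We claim that for smooth $w$ on $C(\mathbb C)$,
$$\begin{aligned}t\int w\,dd^c\rho&=c\int w\,d\nu+O(\eta^{1/2}\|dw\|),\\ t\int w\,dd^c(\xi_iU_k)&=c_{ik}\int w\,d\nu+O(\eta^{1/2}\|dw\|),\end{aligned}\tag{11}$$
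where the integrals on the left are over $C^\circ$.

Let $Y$ be a standard Gaussian vector indexed by $\{0\}\cup I$. For any vector $X\ne0$,
$$\mathbf E|\langle Y,X\rangle|=\sqrt{2/\pi}\,|X|,\qquad\mathbf E\big[(Y_iY_k-\delta_{ik})|\langle Y,X\rangle|\big]=\sqrt{2/\pi}\,\frac{X_iX_k}{|X|}.$$
Take $X=(\eta,(U_k)_{k\in I})$. Then $|X|=\rho$ and $\langle Y,X\rangle=u_a-s$, where $a=\sum_{k\in I}Y_ke_k/r_k$ and $s=-\eta Y_0$. Moreover
$$N(a)=\sum_P|\langle Y,(0,V_P)\rangle|,\qquad tN(a)\ll|Y|,\qquad|a|\mu+|s|\ll\eta|Y|.$$
Lemma 4.1 therefore gives
$$t\int w\,dm_{a,s}=tN(a)\int w\,d\nu+O(|Y|\eta^{1/2}\|dw\|).$$
Taking expectations with the weights $1$ and $Y_iY_k-\delta_{ik}$ proves (11).

*Step 2: energy bounds for $\xi_i$.* The Hessian of $\rho$ in the variables $(U_k)_{k\in I}$ is $\mathcal H=(\mathrm{Id}-\xi\xi^{T})/\rho$. It satisfies $0\le\mathcal H\le\rho^{-1}$, and $d\xi=\mathcal H\,dU$. The $U_k$ are harmonic, so $dd^c\rho=\sum\mathcal H_{ik}\,dU_i\wedge d^cU_k$. As $\mathcal H^2\le\rho^{-1}\mathcal H$, we get
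$$\sum_{i\in I}d\xi_i\wedge d^c\xi_i\le\rho^{-1}dd^c\rho.\tag{12}$$

Let $Q=\{|U_k|\le2\text{ for all }k\in I\}$. Consider $w=\rho\prod_{k\in I}\chi_0(U_k/2)$. It is smooth on $C(\mathbb C)$: near a puncture $P$ it vanishes if $V_P\ne0$, while if $V_P=0$ the $U_k$ with $k\in I$ extend harmonically. By (10), $\|dw\|\ll1$ and $\int w\,d\nu\ll\eta$.

So (11) gives $t\int_Q\rho\,dd^c\rho\ll\eta^{1/2}$. With the test function $1$, it gives $t\int dd^c\rho=c$. Combining these with (12) and $\rho\ge\eta$,
$$\|d\xi_i\|\ll\eta^{-1/2},\qquad\|1_Q\,\rho\,d\xi_i\|\ll\eta^{1/4}.\tag{13}$$

*Step 3: Stokes' theorem.* Put
$$\chi=\prod_{k\in I}\chi_0(U_k)\prod_{k\notin I}\chi_0(U_k/R),\qquad w_k=\chi\cdot(D_kf)(\theta).$$
These functions have compact support in $C^\circ$, contained in $Q$. By (10) and Markov's inequality,
$$\|dw_k\|^2\ll1+R\varepsilon\ll1,\qquad\int w_k\,d\nu=b_k+O(\varepsilon+1/R).\tag{14}$$

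Write
$$d\big(\chi f(\theta)\big)=2\pi\sum_{k\in I}w_k\,d^cU_k+\alpha'+\alpha''.$$
Here $\alpha'$ comes from differentiating the factors $\chi_0(U_k)$ with $k\in I$. It is supported in $Q\cap\{\rho\ge1\}$, and $\|\alpha'\|\ll1$. The form $\alpha''$ collects the terms in $dU_k$ and $d^cU_k$ with $k\notin I$, and $\|\alpha''\|\ll(R\varepsilon)^{1/2}$ by (10).

Stokes' theorem gives $\int d\xi_i\wedge d(\chi f(\theta))=0$. With (13), this yields
$$\Big|\sum_{k\in I}t\int w_k\,d\xi_i\wedge d^cU_k\Big|\ll\eta^{1/4}+(R\varepsilon/\eta)^{1/2}\ll\varepsilon^{1/7}.$$

Since $U_k$ is harmonic,
$$d\xi_i\wedge d^cU_k=dd^c(\xi_iU_k)-d(U_k\,d^c\xi_i).$$
Integrate the last term by parts against $t\,w_k$. As $|U_k|\le\rho$, its contribution is $O(\eta^{1/4})$ by (13) and (14). Applying (11) and (14) to the other term gives
$$\Big|\sum_{k\in I}c_{ik}b_k\Big|\ll\varepsilon^{1/7}\qquad(i\in I).$$

*Step 4: conclusion.* Let $b=(b_k)_{k\in I}$ and $a=\sum_{k\in I}b_ke_k/r_k$. We have $|b|\ll1$. For $l\in I$, (9) and the Cauchy–Schwarz inequality give
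$$p_l|b_l|\ll tN(a)=t\sum_P|\langle b,V_P\rangle|\le c^{1/2}\Big(\sum_{i,k\in I}c_{ik}b_ib_k\Big)^{1/2}\ll\varepsilon^{1/14}.\qquad∎$$

### 4.3. The heat flow

Let $\lambda$ be the Haar probability measure on $\mathbb T$. Let $Y$ be a standard Gaussian vector in $W$, and let $\gamma_r$ be the law of $rY$.

**Proposition 4.3.** *For all $r\ge\mu$ and all Borel sets $\Omega_\sigma\subset\mathbb T$,*
$$\Big|\operatorname{Av}\big((\theta_*\nu*\gamma_r)(\Omega_\sigma)-\lambda(\Omega_\sigma)\big)\Big|\ll(\mu/r)^{1/28}.$$

*Proof.* Put $f_t(\theta)=\mathbf E\,1_\Omega(\theta+\sum_kr_kY_ke_k)$ and $\Phi(t)=\int f_t(\theta)\,d\nu$. As before, we must bound $|\Phi(0)-\Phi(\infty)|$.

We have $\partial_tf_t=t^{-1}\sum_kp_kD_k^2f_t$. By (G), Lemma 4.2 applies to each $D_kf_t$. Hence
$$|\Phi'(t)|\ll\frac{\varepsilon^{1/14}}t\le\frac1t\sum_k(p_k\mu_k)^{1/28}.$$
With $s=td_k/r$ we have $p_k\mu_k=\frac\mu r\cdot\frac s{(1+s)^2}$. The result follows because
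$$\int_0^\infty\Big(\frac{s}{(1+s)^2}\Big)^{1/28}\frac{ds}s<\infty.\qquad∎$$

### 4.4. Proof of Proposition 2.2 for tori

Take $r=c_1\mu$, with $c_1=c_1(n)\ge1$ so large that the bound in Proposition 4.3 is at most $\frac14$. Take $\tau=c_2r$. Let $\Omega_\sigma$ be the set of $\theta\in\mathbb T$ such that $(0,\theta)$ lies within distance $\tau$ of $Z_\sigma(\mathbb C)\subset W\times\mathbb T$.

For $x\in C^\circ$, the point $(0,\theta(x)+rY)$ lies within $|u(x)|+r|Y|$ of $Z$. By Lemma 4.1, the mean of this quantity over $\sigma$, $\nu$ and $Y$ is $O(r)$. For suitable $c_2=c_2(n)$, Markov's inequality therefore gives $\operatorname{Av}(\theta_*\nu*\gamma_r)(\Omega_\sigma)\ge\frac12$. Hence $\lambda(\Omega_\sigma)\ge\frac14$ for some $\sigma$.

For $\theta\in\Omega_\sigma$, (L) shows that the lift of $Z_\sigma$ to the universal cover has volume $\gg\tau^{2m}$ in the ball of radius $2\tau$ about $(0,\theta)$. Integrating over $\theta$ gives
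$$\operatorname{vol}(\mathbb T)\,\tau^{2m}\ll\tau^g\operatorname{vol}_{2m}\big(Z_\sigma\cap\{|u|\le2\tau\}\big).$$

The volume form of $Z_\sigma$ is the sum of the pullbacks of the flat volume forms under the coordinate projections $\mathbb G_m^n\to(\mathbb G_m)^m$. By Bézout's theorem, each projection has degree at most $\deg Z$ on $Z$. Each maps $\{|u|\le2\tau\}$ into a set of volume $O(\tau^m)$. Therefore
$$\operatorname{vol}(\mathbb T)\ll\tau^{g-m}\deg Z.$$

Finally, consider an $n\times g$ matrix whose columns form a basis of $W\cap\mathbb Z^n$. The degree of $G$ is $g!$ times the volume of the convex hull of $0$ and the rows. This is $\ll$ the largest absolute value of a $g\times g$ minor, which is at most $\operatorname{vol}(\mathbb T)$ by the Cauchy–Binet formula. Thus
$$(\deg G/\deg Z)^{1/(g-m)}\ll\tau\ll\mu.$$
Let $\mu$ decrease to $\mu(C)$. This completes the proof of Theorem B. ∎

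## 5. The corollaries

**Proof of Corollary C.** Suppose the set is infinite, and let $V$ be a positive-dimensional component of its Zariski closure. Then $\mu(V)\le\theta$.

Since $V$ meets $X^\circ$, the coset $\langle V\rangle$ is not contained in $X$. So one of the defining sections cuts out on $\langle V\rangle$ a divisor containing $V$, of degree at most $\delta\deg\langle V\rangle$. Hence $V$ is not a coset and $\omega(V)\le\delta$. This contradicts Theorem A or Theorem B. ∎

**Proof of Corollary D.** We show that $m(F)\ge c(2)$.

First let $P(x_1,x_2)$ have algebraic integer coefficients and an absolutely irreducible factor with two-dimensional Newton polygon. That factor defines a curve $V\subset\mathbb G_m^2$ which is not a coset, and $\omega(V)=\deg V$.

Apply (I) on $\mathbb P^2$ to the homogenization of $P$. Here $\bar L^3=0$. The canonical measures are Haar measure on the unit torus at the infinite places, and the Gauss point at the finite places. The Gauss norms of $P$ are at most $1$. With (Z) and Theorem B, this gives
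$$\operatorname{Av}m(P^\sigma)\ge\bar L^2\cdot\operatorname{div}P\ge\bar L^2\cdot V\ge\mu(V)\deg V\ge c(2).\tag{15}$$

Now let $F$ be as in the corollary. Order the variables so that the Newton polytope has two-dimensional projection to the first two coordinates, and write $y=(x_3,\dots,x_n)$. By Gauss's lemma, $F$ is irreducible in $\mathbb Q(y)[x_1,x_2]$. Its absolutely irreducible factors are conjugate, so they have the same Newton polygon. The Minkowski sum of these polygons is two-dimensional, so each of them is.

If $n=2$, (15) finishes the proof. Otherwise, by the Bertini–Noether theorem, (15) applies to $F(\cdot,\cdot,y)$ for every torsion point $y$ in some dense Zariski open set $U\subset\mathbb G_m^{n-2}$ defined over $\mathbb Q$.

The $N$-torsion points of $U$ form a Galois-stable set. So the mean of $m(F(\cdot,\cdot,y))$ over them is at least $c(2)$. As $N\to\infty$, these sets equidistribute in the unit torus. The function $y\mapsto m(F(\cdot,\cdot,y))$ is upper semicontinuous there, and its integral is $m(F)$. Hence $m(F)\ge c(2)$. ∎
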